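# Exit Times of Stable Processes and Regular Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_t$ be the rotationally symmetric $\alpha$-stable process in the plane, $0<\alpha<2$. We prove that, among convex polygons of given area with at most $N$ sides, the regular $N$-gon is the unique maximizer of the integrated mean exit time of $X_t$. For $0<\alpha<1$ it is also the unique minimizer of the initial rate of heat loss, which is a multiple of the fractional perimeter. These are nonlocal forms of the polygonal Saint-Venant and isoperimetric inequalities, and they hold for every $N\ge3$. The proof reduces both statements to the convexity of one function of an angle, which we represent as a Stieltjes transform with two controlled moments.

## 1: Introduction

Let $0<\alpha<2$, let $X_t$ be the process in $\mathbb R^2$ with generator $-(-\Delta)^{\alpha/2}$, and let $\tau$ be its first exit time from a bounded convex domain $D$. We study how the shape of $D$ constrains the heat content and the exit time moments,

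$$q(t)=\int_D P^x(\tau>t)\,dx,\qquad A_n(D)=\int_D E^x[\tau^n]\,dx. \tag{1.1}$$

Thus $A_0$ is the area $|D|$, and $A_1=\int_0^\infty q(t)\,dt$ is the fractional torsional rigidity. When $\alpha<1$, the spectral theorem gives the first term of the heat content asymptotics:

$$\lim_{t\to0}\frac{|D|-q(t)}t=\|(-\Delta)^{\alpha/4}1_D\|_2^2=C_\alpha\operatorname{Per}_\alpha(D), \tag{1.2}$$

where $C_\alpha>0$ and

$$\operatorname{Per}_\alpha(D)=\int_D\int_{D^c}|x-y|^{-2-\alpha}\,dy\,dx$$

is the fractional perimeter.

For Brownian motion, McDonald and Meyers [MM] showed that the moments determine the heat content, and they proposed isoperimetric problems as a use for these invariants. Among all domains of given area the disc is extremal, both for Brownian motion and for stable processes (cf [KMM], [BM], [FS]).

Pólya and Szegő [PS] conjectured that among $N$-gons the regular one is extremal for the torsional rigidity and the principal eigenvalue of the Laplacian. Steiner symmetrization proves this only for $N=3,4$. Following partial results in [GHL] and [CGHL], the conjectures were recently settled by Wang [W], by Li [L] for the eigenvalue, and by Bogosel, Bucur and Fragalà [BBF2] for the torsional rigidity.

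Those theorems concern local operators. For nonlocal energies, triangles and quadrilaterals can again be treated by Steiner symmetrization (cf [BCT]). With more sides the analogous statement can fail: there are decreasing radial kernels for which the regular polygon is not optimal [BBF1]. To our knowledge, the case $N\ge5$ has remained open for $A_1$ and for $\operatorname{Per}_\alpha$, even among convex polygons. Our first result is the following.

**Theorem 1.1.** *Let $0<\alpha<2$ and $N\ge3$. Let $P$ be a convex polygon with at most $N$ sides, and let $P^*$ be a regular $N$-gon of the same area. Then*

$$A_1(P)\le A_1(P^*),$$

*with equality only if $P$ is congruent to $P^*$.*

In particular, the two moments $A_0$ and $A_1$ identify the regular polygon among convex $N$-gons. The same proof controls the heat content at time zero.

**Theorem 1.2.** *Let $0<\alpha<1$, and let $P$ and $P^*$ be as in Theorem 1.1. Then*

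$$\operatorname{Per}_\alpha(P)\ge\operatorname{Per}_\alpha(P^*),$$

*with equality only if $P$ is congruent to $P^*$.*

To prove these theorems we pass to the Caffarelli–Silvestre extension. We cut the whole plane, and the half-space above it, into at most $2N$ convex cells. We then rearrange each cell into a wedge containing a right triangle. What remains is to show that a normalized area of this triangle is a convex function of its angle.

Comparison of cells with triangles goes back to Solynin and Zalgaller [SZ], and mixed problems on cells or triangles are also used in the recent local work [GHL], [L], [BBF2]. Cuts that balance a signed measure go back to Payne and Weinberger [PW].

Two steps are specific to the nonlocal problem. The first is an exchange of entire vertical columns of the extension (Lemma 3.3). The second is the fact that the $2/\alpha$ power of the energy of the triangle is a Stieltjes function of its squared aspect ratio (Proposition 2.3). This gives the convexity for all $\alpha$ at once, with no conformal mapping and no computer assistance.

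The convexity also yields a honeycomb theorem for convex partitions.

**Theorem 1.3.** *Suppose that a convex polygon $Q$ with at most six sides is partitioned into convex polygons $P_1,\dots,P_k$. Let $H$ be a regular hexagon of area $|Q|/k$. Then*

$$\min_i\frac{A_1(P_i)}{|P_i|}\le\frac{A_1(H)}{|H|}\quad(0<\alpha<2),\qquad \max_i\frac{\operatorname{Per}_\alpha(P_i)}{|P_i|}\ge\frac{\operatorname{Per}_\alpha(H)}{|H|}\quad(0<\alpha<1).$$

We remark that our proof uses the convexity of $P$. We do not obtain the corresponding inequalities for nonconvex polygons, for the higher moments, for the principal eigenvalue, or for $q(t)$ at a fixed positive time.

## 2: Extensions and Stieltjes transforms

Throughout, $a=\alpha/2$. Let $K$ be an open convex subset of $\mathbb R$ or $\mathbb R^2$. For a function $U$ on $K\times(0,\infty)$, set

$$E_K(U)=c_a\int_0^\infty\!\!\int_K\zeta^{1-2a}\big(|\nabla U|^2+U_\zeta^2\big)\,dx\,d\zeta,\qquad c_a=\frac{2^{2a-1}\Gamma(a)}{\Gamma(1-a)}. \tag{2.1}$$

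Here $\nabla$ acts only on the variable in $K$. We consider functions of finite energy whose trace $f=U(\cdot,0)$ lies in $L^2(K)$.

Recall the extension theorem ([CS], [ST]). If $L\ge0$ is the Neumann Laplacian of $K$, then the least energy of a function with trace $f$ is $\|L^{a/2}f\|_2^2$. It is attained by

$$U(\cdot,\zeta)=\frac{\zeta^{2a}}{4^a\Gamma(a)}\int_0^\infty e^{-tL}f\;e^{-\zeta^2/4t}\,t^{-1-a}\,dt. \tag{2.2}$$

We treat Theorems 1.1 and 1.2 together, as cases (T) and (S). In case (S) we assume $a<1/2$.

**Definition 2.1.** Let $R\subset K$ be bounded, open and convex. Call $U$ *admissible* for $(K,R)$ if its trace satisfies

- (T) $f=0$ on $K\setminus R$ and $\int_Rf=|R|$, or
- (S) $f=1_R$,

according to the case. Let $m(K,R)$ be the infimum of $E_K(U)/|R|$ over admissible $U$. When $K$ is the whole space, write $m(R)$.

By the extension theorem,

$$m(D)=\frac{|D|}{A_1(D)}\ \text{ in case (T)},\qquad m(D)=\frac{C_\alpha\operatorname{Per}_\alpha(D)}{|D|}\ \text{ in case (S)}. \tag{2.3}$$

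Dilation by $\lambda$ multiplies $m$ by $\lambda^{-2a}$.

Let $m_n$ be the value of $m$ for the unit ball of $\mathbb R^n$. Getoor's formula [G] for that ball is

$$E^x[\tau]=\frac{\Gamma(n/2)}{4^a\Gamma(1+a)\Gamma(n/2+a)}(1-|x|^2)^a.$$

Averaging it gives, in case (T),

$$m_n=4^a\,\frac{\Gamma(\frac n2+a)\Gamma(\frac n2+1+a)}{\Gamma(\frac n2)\Gamma(\frac n2+1)}. \tag{2.4}$$

In case (S), Plancherel's theorem and the Weber–Schafheitlin integral give

$$m_n=n\int_0^\infty J_{n/2}(t)^2\,t^{2a-1}dt=\frac{n\,\Gamma(1-2a)\,\Gamma(\frac n2+a)}{2^{1-2a}\,\Gamma(1-a)^2\,\Gamma(\frac n2+1-a)}. \tag{2.5}$$

For $0<\theta<\pi/2$, put $s=\tan\theta$ and $z=s^2$. Consider the wedge and the right triangle

$$W_\theta=\{0<x_2<sx_1\},\qquad T_\theta=W_\theta\cap\{x_1<1\}.$$

Define

$$\psi(z)=\left(\frac{m(W_\theta,T_\theta)}{m_2}\right)^{1/a},\qquad h(\theta)=s\,\psi(s^2),\qquad h(0)=0. \tag{2.6}$$

If $(W,T)$ is similar to $(W_\theta,T_\theta)$, then scaling gives

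$$m(W,T)=m_2\left(\frac{h(\theta)}{2|T|}\right)^a. \tag{2.7}$$

The minimizer for a regular $N$-gon $P^*$ is unique, and hence has the symmetries of $P^*$. Therefore

$$m(P^*)=m_2\left(\frac{N\,h(\pi/N)}{|P^*|}\right)^a. \tag{2.8}$$

**Lemma 2.2.** *For every $z>0$,*

$$\frac1{1+z/3}\le\psi(z)\le1\qquad\text{and}\qquad\psi(z)\ge\frac{e^2}{16}>\frac49.$$

*Proof.* Let $U_2(r,\zeta)$ be the radial minimizer for the unit disc. Then $U_2(x_1,\zeta)$ is admissible for $(W_\theta,T_\theta)$ and has energy $m_2|T_\theta|$. Thus $\psi\le1$.

For the lower bounds, let $U$ be any admissible function.

*Rays.* The ray at angle $\phi$ meets $T_\theta$ in a segment of length $\rho=(1+\tan^2\phi)^{1/2}$. Let $\bar f$ be the mean of $f$ on this segment with respect to $r\,dr$. The restriction of $U$ to the half-plane above the ray defines a radial function, which we compare with the minimizer for the disc of radius $\rho$. Discarding the angular derivative, we obtain

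$$\frac{E_{W_\theta}(U)}{|T_\theta|}\ge m_2\langle\rho^{-2a}\bar f^2\rangle,$$

where the average is taken with $\tan\phi$ uniform on $(0,s)$. Since $\langle\bar f\rangle=1$, the Cauchy–Schwarz and Jensen inequalities bound the right side below by

$$\frac{m_2}{\langle\rho^{2a}\rangle}\ge m_2\langle\rho^2\rangle^{-a}=m_2(1+z/3)^{-a}.$$

*Lines.* Now discard the derivative in $x_2$. A line $x_2=\text{const}$ meets $W_\theta$ in a half-line, whose initial segment of length $\ell=1-x_2/s$ lies in $T_\theta$. Lines with $x_2\ge s$ may be ignored. Reflecting across the endpoint and comparing with the interval $(-\ell,\ell)$, we obtain

$$\frac{E_{W_\theta}(U)}{|T_\theta|}\ge m_1\langle\ell^{-2a}\bar f^2\rangle.$$

Here $\bar f$ is the mean of $f$ on the segment, and $\ell$ has density $2\ell$ on $(0,1)$.

In case (T), the right side is at least $m_1/\langle\ell^{2a}\rangle=(1+a)m_1$. In case (S), it equals $m_1/(1-a)$. By (2.4) and (2.5), $\psi^a\ge\gamma(a)$, where respectively

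$$\gamma(a)=\frac{2\,\Gamma(\frac12+a)\Gamma(\frac32+a)}{\pi\,\Gamma(1+a)^2},\qquad \gamma(a)=\frac{\Gamma(\frac12+a)\Gamma(1-a)}{2\,\Gamma(\frac32-a)\Gamma(1+a)}.$$

In both cases $\log\gamma$ vanishes at $0$ and has derivative $2-4\log2$ there. It is also convex, because the trigamma function is convex (first case) and decreasing (second case). Hence $\gamma(a)\ge(e^2/16)^a$. ∎

The same restriction to lines, combined with the fractional Poincaré inequality on an interval, shows that $\|f\|_2^2\le C\,E_{W_\theta}(U)$ whenever $f$ vanishes off $T_\theta$. So the energy is a Hilbert norm on such functions.

Stieltjes representations of minimal energies are familiar from the theory of composites (cf [GP]). The point of the next result is that the representation survives raising the energy to the power $1/a>1$.

**Proposition 2.3.** *There is a probability measure $\nu$ on $[0,\infty)$ such that*

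$$\psi(z)=\frac49+\frac59\int\frac{d\nu(b)}{1+bz},\qquad\int b\,d\nu(b)\le\frac35. \tag{2.9}$$

*Proof.* Work on the fixed pair $(W_{\pi/4},T_{\pi/4})$. Let $E_1,E_2,E_3$ be the parts of the energy containing $U_{x_1},U_{x_2},U_\zeta$, each divided by $|T_{\pi/4}|$. For positive $w_1,w_2,w_3$, let $F(w_1,w_2,w_3)$ be the minimum of $\sum w_jE_j(U)$ over admissible $U$. Put $\Phi(w)=F(1,w,1)$. Rescaling $x_2$, and rescaling $\zeta$, give respectively

$$m(W_\theta,T_\theta)=\Phi(1/z),\qquad F(1,w,w)=w^{1-a}\Phi(w). \tag{2.10}$$

We continue $F$ analytically. Extend the $E_j$ to complex bilinear forms. The complex admissible functions form an affine space $U_0+\mathcal N$, where $U_0$ is real and $\mathcal N$ is closed and invariant under conjugation.

Suppose that $w_1,w_2,w_3$ lie in an open half-plane whose boundary contains $0$. By the Lax–Milgram lemma, there is a unique $U\in U_0+\mathcal N$ with

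$$\sum w_jE_j(U,\varphi)=0\qquad\text{for all }\varphi\in\mathcal N,$$

and $U$ depends holomorphically on the $w_j$. So $F=\sum w_jE_j(U,U)$ is holomorphic. Since $\bar U-U\in\mathcal N$, we also have $F=\sum w_jE_j(U,\bar U)$. Thus $F$ is a nontrivial combination of the $w_j$ with nonnegative coefficients.

It follows that $\Phi$ is holomorphic and nonzero on $\mathbb C\setminus(-\infty,0]$, and that the second identity in (2.10) holds there. For $\operatorname{Im}w>0$, both $\Phi(w)$ and $w^{1-a}\Phi(w)$ have argument in $[0,\arg w]$. Hence

$$0\le\arg\Phi(w)\le a\arg w.$$

Consequently $\psi(z)=(\Phi(1/z)/m_2)^{1/a}$ is holomorphic off $(-\infty,0]$, is positive on $(0,\infty)$, and has nonpositive imaginary part in the upper half-plane. Every such function has the form $c+\int_{[0,\infty)}(z+t)^{-1}d\varrho(t)$ with $c\ge0$ and $\varrho\ge0$ (cf [SSV, Chapter 7]).

Since $\psi\le1$, we may rewrite this as $\psi(z)=\int(1+bz)^{-1}d\nu_0(b)$ for a finite measure $\nu_0$ on $[0,\infty)$. Letting $z\to0$ in Lemma 2.2 shows that $\nu_0$ has mass $1$ and first moment at most $1/3$. Letting $z\to\infty$ shows that $\nu_0(\{0\})\ge4/9$. Writing $\nu_0=\frac49\delta_0+\frac59\nu$ gives (2.9). ∎

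**Corollary 2.4.** *The function $h$ is strictly convex on $[0,\pi/2)$.*

*Proof.* Differentiating (2.6) and (2.9) gives

$$h''(\theta)=\frac{10}9\,s(1+z)\left(\frac45+\int\Big(g_1(bz)+\frac{g_2(bz)}z\Big)d\nu(b)\right), \tag{2.11}$$

where

$$g_1(r)=\frac{1-3r}{(1+r)^3},\qquad g_2(r)=\frac{r^2-3r}{(1+r)^3}.$$

We have

$$g_1'=\frac{6(r-1)}{(1+r)^4},\qquad g_1''=\frac{30-18r}{(1+r)^5},$$

$$g_2'=\frac{-r^2+8r-3}{(1+r)^4},\qquad g_2''=\frac{2r^2-26r+20}{(1+r)^5}.$$

Thus $g_1$ is convex and decreasing on $[0,1]$, and attains its minimum $-1/4$ at $1$. Likewise, $g_2$ is convex and decreasing on $[0,r_0]$, where $r_0=4-\sqrt{13}\in(0.39,0.40)$. It attains its minimum at $r_0$, and $g_2(r_0)>-0.38$.

So $g_1(\min(r,1))$ and $g_2(\min(r,r_0))$ are convex nonincreasing minorants of $g_1$ and $g_2$. Put $r=3z/5$. By Jensen's inequality and (2.9), the large parenthesis in (2.11) is at least

$$\frac45+g_1(\min(r,1))+\frac3{5r}\,g_2(\min(r,r_0)).$$

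We check that this is positive.

- For $0<r\le r_0$, it equals $4r^2(3+r)/\big(5(1+r)^3\big)$.
- For $r_0\le r\le\frac12$, it exceeds $0.8-0.149-0.585$.
- For $r\ge\frac12$, it exceeds $0.8-0.25-0.456$.

Finally, $h$ is continuous at $0$ because $\psi\le1$. ∎

## 3: Rearrangement in a cone

**Definition.** A *cell* of opening $\theta>0$ is a triple $(K,R,C)$ which, in suitable orthonormal coordinates $(x,y)$, has the following form.

1. $C$ is the closed convex cone spanned by $e_1=(\sin\phi,\cos\phi)$ and $e_2=(\sin(\phi+\theta),\cos(\phi+\theta))$, where $0\le\phi<\phi+\theta<\pi/2$.
2. $K$ is an intersection of finitely many open half-planes, and $K-C\subset K$.
3. $R=K\cap\{y>0\}$ is nonempty and bounded.

A *test function* for a pair $(K,R)$ is a nonnegative Lipschitz function on $\overline K\times[0,\infty)$ with bounded support, whose trace vanishes on $K\setminus R$. Fix $\mu>0$ and $\sigma\ge0$, and put $G(t)=2\mu t-\sigma t^2$.

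**Proposition 3.1.** *Let $(K,R,C)$ be a cell of opening $\theta$. Let $(W,T)$ be similar to $(W_\theta,T_\theta)$, with $|T|=|R|$. Then every test function $U$ for $(K,R)$, with trace $f$, satisfies*

$$E_K(U)-\int_RG(f)\ \ge\ \min_V\Big(E_W(V)-\int_TG(v)\Big), \tag{3.1}$$

*where $V$ ranges over functions whose trace $v$ vanishes off $T$.*

We replace the gradient by the degenerate gauge

$$H(p)=\max\{p\cdot v:\ v\in C,\ |v|\le1\}\le|p|,$$

for which the boundary of $K$ costs nothing. This view of isoperimetry in cones appears in [CRS]. Set

$$J_K(U)=c_a\int_0^\infty\!\!\int_K\zeta^{1-2a}\big(H(\nabla U)^2+U_\zeta^2\big)-\int_KG(f).$$

It suffices to bound $J_K(U)$ from below by the right side of (3.1).

The first step is an anisotropic Steiner symmetrization (cf [V]). Choose area-preserving linear coordinates $(\xi,\eta)$ with

$$\xi(e_1)=0,\qquad\eta(e_1)=1,\qquad\xi(e_2)>0,\qquad0<\eta(e_2)\le\cos\theta. \tag{3.2}$$

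Then $C=\{0\le\xi\le\kappa\eta\}$ for some $\kappa>0$, and $0\le\eta\le1$ on the unit vectors of $C$. Write $H(p,q)$ for the value of $H$ when the derivatives in $\xi$ and $\eta$ are $p$ and $q$. It follows that

$$H(p,q)\ge q^+,\qquad H(p,q+q')\le H(p,q)+(q')^+. \tag{3.3}$$

If a convex set $\Omega$ has bounded slices $\eta=\text{const}$, of length $w(\eta)$, put $\Omega^\#=\{-w(\eta)<\xi<0\}$.

**Lemma 3.2.** *Let $K$ satisfy condition 2 and have bounded slices, and let $R\subset K$ be bounded, open and convex. Let $U$ be a test function for $(K,R)$, and let $\varepsilon>0$. Then there is a test function $U^\#$ for $(K^\#,R^\#)$ with*

$$J_{K^\#}(U^\#)\le J_K(U)+\varepsilon.$$

*Moreover, its extension by zero to $\{\xi\le0\}\times[0,\infty)$ is Lipschitz and nondecreasing in $\xi$.*

*Proof.* Write $K=\{\rho>0\}$, where $\rho$ is the minimum of finitely many affine functions. Since $K-C\subset K$, we have $H(\nabla\rho)=0$ almost everywhere. Replacing $U$ by $\min(U,(M\rho-1)^+)$ therefore does not increase the energy terms of $J_K$. For large $M$ it changes the last term by less than $\varepsilon$. So we may assume that $U$ vanishes near $\partial K$, and we extend it by zero.

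For each $(\eta,\zeta)$, let $U^\#$ be the nondecreasing rearrangement of $U(\cdot,\eta,\zeta)$ on the half-line $\xi\le0$. It is Lipschitz, it has the required supports, and $\int G(f)$ is unchanged. Rearrangement is a contraction in $L^2$, so $\int U_\zeta^2$ does not increase for almost every $\zeta$. It remains to prove that

$$\int_{\xi<0}H(\nabla u^\#)^2\le\int H(\nabla u)^2 \tag{3.4}$$

for each layer $u=U(\cdot,\zeta)$.

Suppose first that $u$ is piecewise linear, with $u_\xi\ne0$ almost everywhere on $\{u>0\}$. Let $\omega(\eta,t)$ be the length of $\{u(\cdot,\eta)>t\}$. For almost every $(\eta,t)$ this set has finitely many endpoints. At the $i$th endpoint, put $\delta_i=1/|u_\xi|$ and $q_i=u_\eta/|u_\xi|$. Then

$$-\omega_t=\sum\delta_i,\qquad\omega_\eta=\sum q_i.$$

The gradient of $u^\#$ at the corresponding point is $(1,\omega_\eta)/|\omega_t|$. At the first endpoint $u_\xi>0$, so (3.3) gives

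$$H(1,\omega_\eta)\le H(1,q_1)+\sum_{i>1}q_i^+\le\sum_i\delta_iH(\nabla u)_i.$$

By the Cauchy–Schwarz inequality,

$$\frac{H(1,\omega_\eta)^2}{|\omega_t|}\le\sum_i\delta_iH(\nabla u)_i^2.$$

Integrating in $\eta$ and $t$ gives (3.4).

A general layer is an $H^1$ limit of such functions. Their rearrangements converge in $L^2$, and are bounded in $H^1$ by the classical Steiner inequality. Since $H^2$ is convex, (3.4) passes to the limit. ∎

The second step turns a cell into a wedge without changing the area above the base.

**Lemma 3.3.** *Let $U$ be a test function for a cell $(K,R,C)$, and let $\varepsilon>0$. There is a translate $W$ of $-\operatorname{int}C$, with $T'=W\cap\{y>0\}$ of area $|R|$, and a test function $\tilde U$ for $(W,T')$ such that*

$$J_W(\tilde U)\le J_K(U)+\varepsilon.$$

*Proof.* Take $\eta=y/\cos\phi$, which satisfies (3.2). The slices of $K$ are bounded because $R$ is bounded. By Lemma 3.2, we may replace $(K,R,U)$ by $(K^\#,R^\#,U^\#)$. Thus

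$$K=\{\eta<\eta_1,\ -w(\eta)<\xi<0\},$$

and $U$ is nondecreasing in $\xi$ on $\{\xi\le0\}$ and vanishes there outside $\overline K$. The condition $K-C\subset K$ says that $w(\eta)+\kappa\eta$ is nonincreasing on $(-\infty,\eta_1)$.

Let $W=\{-\kappa(\eta_2-\eta)<\xi<0\}$, with $\eta_2$ chosen so that $|T'|=|R|$. By monotonicity and the equality of areas, there is $\eta_*>0$ with the following property. Below height $\eta_*$ the slices of $W$ are contained in those of $K$, and above it they contain those of $K$. Put

$$Z=R\setminus T',\qquad Z'=T'\setminus R.$$

These sets have equal area. The first lies below $\eta_*$ and the second above. If the area is zero, take $\tilde U=U|_W$.

Otherwise we fill $Z'$ using a column taken from $Z$. For a Lipschitz function $g\ge0$ on $[0,\infty)$ with bounded support, put

$$\Lambda(g)=c_a\int_0^\infty\zeta^{1-2a}g'(\zeta)^2\,d\zeta-G(g(0)).$$

This functional satisfies

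$$\Lambda(\max(g,\tilde g))+\Lambda(\min(g,\tilde g))=\Lambda(g)+\Lambda(\tilde g). \tag{3.5}$$

Write $U_p=U(p,\cdot)$ for the column above $p$. Choose $p_0=(\xi_0,\eta_0)\in Z$ for which $\Lambda(U_{p_0})$ is at most the mean of $\Lambda(U_p)$ over $Z$. Given $\delta>0$, choose $g$ which minimizes $\Lambda$ to within $\delta$ among Lipschitz functions with $0\le g\le U_{p_0}$. Define

$$\tilde U_p=\begin{cases}U_p,&p\in\overline W,\ \eta\le\eta_0,\\ \max(U_p,g),&p\in\overline W,\ \eta\ge\eta_0.\end{cases}$$

On $\overline W\cap\{\eta=\eta_0\}$ we have $\xi\ge\xi_0$, so $U_p\ge U_{p_0}\ge g$. The two definitions therefore agree there, and $\tilde U$ is a test function for $(W,T')$.

Almost everywhere, $\nabla\tilde U$ equals $\nabla U$ or $0$. So the term containing $H$ does not increase. The remaining terms form the integral of $\Lambda$ over the columns, which we estimate by region.

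- On $T'\cap R$, (3.5) and the choice of $g$ give $\Lambda(\tilde U_p)\le\Lambda(U_p)+\delta$.
- On $Z'$ we have $\tilde U_p=g$, and $\Lambda(g)\le\Lambda(U_{p_0})+\delta$. Hence $Z'$ contributes at most $\int_Z\Lambda(U_p)\,dp+\delta|Z'|$.
- Where $y\le0$, we have only discarded columns with trace zero, and these have $\Lambda\ge0$.

Thus $J_W(\tilde U)\le J_K(U)+\delta|R|$, and $\delta$ is arbitrary. ∎

The third step shows that, for a right triangle, nothing was lost in passing to the gauge $H$.

**Lemma 3.4.** *Let $W$ be a translate of $-\operatorname{int}C$. Let $T$ be the triangle cut from $W$ by a line perpendicular to $e_1$. Then the minimizer $V$ in (3.1) satisfies $\nabla V\in C$ almost everywhere.*

*Proof.* We use a synchronous coupling (cf [AB]). The outer unit normals $n_1,n_2$ of the two edges of $W$ span the dual cone $C^*$, and $n_1\cdot n_2=-\cos\theta$. Call a function on $W$ *increasing* if its value at $p$ is at least its value at $p'$ whenever $p-p'\in C^*$.

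Let $Y,Y'$ be normally reflected Brownian motions in $W$, driven by the same Brownian path (cf [T]), with $Y_0-Y_0'\in C^*$. Write $Y-Y'=\beta_1n_1+\beta_2n_2$. The continuous process $\beta_1$ can decrease only when $Y$ is on the first edge. At such times $(Y-Y')\cdot n_1\ge0$, that is, $\beta_1\ge\beta_2\cos\theta$. On every bounded time interval, the negative parts therefore satisfy

$$\sup\beta_1^-\le\cos\theta\,\sup\beta_2^-.$$

The same holds with the indices exchanged, so both suprema vanish. Thus $Y-Y'$ remains in $C^*$.

Hence $e^{-tL}$ preserves increasing functions. If we run both motions with the same $a$-stable subordinator, we also get an order-preserving coupling of the process generated by $-L^a$.

Because $e_1\in C$, the function $1_T$ is increasing on $W$. For $\sigma>0$, the Feynman–Kac formula now shows that

$$v_M=\mu\,(L^a+\sigma+M1_{W\setminus T})^{-1}1_T$$

is increasing. As $M\to\infty$, monotone convergence of quadratic forms gives $v_M\to v$ in $L^2$, where $v$ is the trace of $V$. The case $\sigma=0$ follows by letting $\sigma\to0$, using the Poincaré inequality noted after Lemma 2.2.

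By (2.2), each layer $V(\cdot,\zeta)$ is increasing. So $\nabla V\in C^{**}=C$. ∎

*Proof of Proposition 3.1.* Apply Lemma 3.3. Let $\ell_1,\ell_2$ be the lengths of the sides of $T'$ parallel to $e_1,e_2$. Then

$$\frac{\ell_1}{\ell_2}=\frac{\cos(\phi+\theta)}{\cos\phi}\le\cos\theta.$$

Now apply Lemma 3.2 to $(W,T')$, in new coordinates (3.2) with

$$\eta(e_2)=k=\sqrt{(\ell_1/\ell_2)\cos\theta}\ \in[\ell_1/\ell_2,\cos\theta].$$

The wedge is replaced by a translate of itself. The vertices of $T'$ lie at depths $0$, $\ell_1$ and $k\ell_2\ge\ell_1$ below the apex, as measured by $\eta$. So $T=(T')^\#$ is the triangle in the wedge whose sides along $e_1$ and $e_2$ have lengths $k\ell_2$ and $\ell_1/k$. Their ratio is $\cos\theta$. Hence the third side of $T$ is perpendicular to $e_1$, and $|T|=|R|$.

It remains to bound $J_W(U)$ for a test function $U$ for $(W,T)$, with trace $f$. For $c\in C$ we have $H(p)^2\ge2p\cdot c-|c|^2$. We use this with $c=\nabla V$, as Lemma 3.4 permits. Together with the Euler–Lagrange equation $E_W(U,V)=\int_T(\mu-\sigma v)f$, it gives

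$$\begin{aligned}J_W(U)&\ge2E_W(U,V)-E_W(V)-\int_TG(f)\\&=\sigma\int_T(f^2-2vf)-E_W(V)\\&\ge-\sigma\int_Tv^2-E_W(V).\end{aligned}$$

The last expression is the minimum in (3.1). ∎

## 4: Proof of Theorem 1.1 and Theorem 1.2

Let $P$ be an open convex polygon with $n\le N$ sides. Put $m=m(P)$, and let $U$ be the minimizer for $(\mathbb R^2,P)$, with trace $f\ge0$. Define

$$\omega(p)=c_a\int_0^\infty\zeta^{1-2a}\big(|\nabla U|^2+U_\zeta^2\big)(p,\zeta)\,d\zeta-m\,(2f-1_P)(p). \tag{4.1}$$

Then $\omega\in L^1(\mathbb R^2)$, $\int\omega=0$, and $\omega\ge0$ outside $P$.

We claim that $\omega>0$ at all points of $P$ sufficiently near $\partial P$. Let $d$ be the distance from $p\in P$ to $\partial P$.

In case (T), $f(p)=mE^p[\tau]\le Cd^a$, by comparison with a strip and Getoor's formula. So $1-2f>0$ for small $d$.

In case (S), comparison with a supporting half-plane in (2.2) gives $U(p,d)\le1-c$, with $c>0$ depending only on $a$. Since $U(p,0)=1$, the Cauchy–Schwarz inequality shows that the integral in (4.1) is at least $c'd^{-2a}$. This proves the claim.

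**Proposition 4.1.** *There are at most $2n$ cells $(K,R,C)$ with the following properties. The sets $K$ are disjoint, $R=K\cap P$, the openings add up to $2\pi$, and $\int_K\omega\le0$ for each cell.*

*Proof.* Let $d_i$ be the signed distance to the line containing the $i$th side $S_i$, taken positive on $P$. Fix a small $\delta>0$. For $t$ in the simplex $\{t_i\ge\delta,\ \sum t_i=1\}$, put

$$K_i(t)=\{d_i/t_i<d_j/t_j\ \text{ for all }j\ne i\}.$$

These convex sets partition the plane up to finitely many lines. The set $K_i$ meets $\{d_i=0\}$ in the open side $S_i$, and $K_i\cap P=K_i\cap\{d_i>0\}$.

The functions $F_i(t)=\int_{K_i(t)}\omega$ are continuous and add up to zero. If $t_i=\delta$, then $K_i\cap P$ is nonempty and lies within distance $n\delta\operatorname{diam}P$ of the line $d_i=0$. For small $\delta$, the claim above then gives $F_i(t)>0$.

Thus the closed sets $\{F_i\le0\}$ cover the simplex, and the $i$th set misses the face $t_i=\delta$. By the Knaster–Kuratowski–Mazurkiewicz lemma, they have a common point. Fix such a point $t$.

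The recession cones

$$\Gamma_i=\{v:\ \nabla d_i\cdot v/t_i\le\nabla d_j\cdot v/t_j\ \text{ for all }j\}$$

cover the plane and have disjoint interiors. Since $P$ is bounded, $\nabla d_i\cdot v<0$ for every nonzero $v\in\Gamma_i$. Discard those $K_i$ for which $\Gamma_i$ has empty interior. For each remaining $i$, take orthonormal coordinates with $y=d_i$.

If the outer normal $-\nabla d_i$ is not interior to $\Gamma_i$, then $(K_i,K_i\cap P,-\Gamma_i)$ is a cell, after reversing $x$ if necessary.

Otherwise, $K_i\cap P$ lies in a triangle with base $S_i$ and acute base angles. Consider the integral of $\omega$ over $K_i\cap\{x<x_0\}$ as $x_0$ crosses $S_i$.

- Near the left end of $S_i$ it is positive, because this set meets $P$ only near a vertex.
- Near the right end it is negative, because the complementary integral is positive and $F_i(t)\le0$.

Choose $x_0$ where it vanishes, and cut $K_i$ along $x=x_0$. The two pieces have nonpositive integral. They are cells, whose cones are the two parts of $-\Gamma_i$ on either side of the vertical. ∎

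**Proposition 4.2.** *Each cell of Proposition 4.1, of opening $\theta$, satisfies*

$$2|R|\ge(m_2/m)^{1/a}\,h(\theta). \tag{4.2}$$

*Proof.* We first check that (3.1) applies to $U$. By shrinking $P$ slightly and mollifying, approximate $f$ in $H^a(\mathbb R^2)$ by nonnegative functions in $C_c^\infty(P)$. The extension (2.2) of such a function is smooth for $\zeta>0$ and tends to zero at infinity. It differs from its trace by $O(\zeta^{2a})$, both uniformly and in $L^2$.

Make this extension affine in $\zeta$ on $[0,\delta]$, subtract $\delta$, and take the positive part. This produces test functions which converge in energy as $\delta\to0$, with traces converging in $L^2$. Hence (3.1) holds for $U|_K$.

The condition $\int_K\omega\le0$ reads

$$E_K(U)\le m\Big(2\int_Rf-|R|\Big).$$

In case (T), take $G(t)=2mt$. The left side of (3.1) is at most $-m|R|$, and the right side equals $-m^2|T|/m(W,T)$. So $m(W,T)\le m$.

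In case (S), take $G(t)=\sigma(2t-t^2)$. Then (3.1) gives, for every $\sigma>0$, a function $V_\sigma$ whose trace $v_\sigma$ vanishes off $T$, with

$$E_W(V_\sigma)+\sigma\int_T(v_\sigma-1)^2\le m|T|.$$

A weak limit as $\sigma\to\infty$ has trace $1_T$ and energy at most $m|T|$. Again $m(W,T)\le m$.

In both cases, (4.2) follows from (2.7). ∎

*Proof of Theorem 1.1 and Theorem 1.2.* List the openings of the cells as $\theta_1,\dots,\theta_{2N}$, adding zeros if there are fewer than $2N$ cells. Their sum is $2\pi$. Summing (4.2) and applying Corollary 2.4 gives

$$2|P|\ \ge\ (m_2/m)^{1/a}\sum_{k=1}^{2N}h(\theta_k)\ \ge\ (m_2/m)^{1/a}\,2N\,h(\pi/N). \tag{4.3}$$

By (2.8), this says that $m(P)\ge m(P^*)$. By (2.3), these are the asserted inequalities.

Suppose that equality holds. By strict convexity, there are exactly $2N$ cells, each of opening $\pi/N$. By equality in (4.2), each has area $|R|=|P|/2N$.

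In particular, $n=N$ and every $K_i$ was cut in two. Each $\Gamma_i$ therefore has opening $2\pi/N$ and is bisected by the outer normal of $S_i$. Since the $\Gamma_i$ tile the plane, $P$ is equiangular.

Let $S_i$ be a shortest side, and let $P_0$ be the regular $N$-gon with this side length and the same normals as $P$. Since $K_i+\Gamma_i\subset K_i$, the set $K_i\cap P$ lies in the isosceles triangle with base $S_i$ and apex angle $2\pi/N$. Hence

$$|P|=N\,|K_i\cap P|\le|P_0|.$$

On the other hand, subtracting the side vectors of $P_0$ from those of $P$ gives the side vectors of a convex polygon $P_1$, possibly degenerate. Up to translation, $P=P_0+P_1$, so $P$ contains a translate of $P_0$. The area inequality forces $P$ to be that translate. ∎

## 5: Proof of Theorem 1.3

The passage from a polygonal inequality to a honeycomb theorem follows Fejes Tóth [F] and Bucur, Fragalà, Velichkov and Verzini [BFVV]. Let $N_i$ be the number of sides of $P_i$. We recall the following consequence of Euler's formula (cf [F]): if a convex polygon with at most six sides is partitioned into $k$ convex polygons, then $\sum N_i\le6k$.

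*Proof of Theorem 1.3.* Put $\bar m=\max_im(P_i)$. Applying (4.3) to each $P_i$ and summing gives

$$|Q|\ge(m_2/\bar m)^{1/a}\sum_iN_i\,h(\pi/N_i).$$

The sum on the right consists of at most $6k$ values of $h$, at angles whose total is $k\pi$. Adding zero angles and using Corollary 2.4, we see that it is at least $6k\,h(\pi/6)$. By (2.8), this gives $\bar m\ge m(H)$. In view of (2.3), this is the first assertion in case (T) and the second in case (S). ∎

## References

[AB] R. Atar and K. Burdzy, *On Neumann eigenfunctions in lip domains*, J. Amer. Math. Soc. 17 (2004).

[BM] R. Bañuelos and P. Méndez-Hernández, *Symmetrization of Lévy processes and applications*, J. Funct. Anal. 258 (2010).

[BBF1] B. Bogosel, D. Bucur and I. Fragalà, *The nonlocal isoperimetric problem for polygons: Hardy–Littlewood and Riesz inequalities*, Math. Ann. 389 (2024).

[BBF2] B. Bogosel, D. Bucur and I. Fragalà, *Proof of the polygonal Saint-Venant inequality conjectured by Pólya–Szegö*, arXiv:2611.24573.

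[BCT] M. Bonacini, R. Cristoferi and I. Topaloglu, *Riesz-type inequalities and overdetermined problems for triangles and quadrilaterals*, J. Geom. Anal. 32 (2022).

[BFVV] D. Bucur, I. Fragalà, B. Velichkov and G. Verzini, *On the honeycomb conjecture for a class of minimal convex partitions*, Trans. Amer. Math. Soc. 370 (2018).

[CRS] X. Cabré, X. Ros-Oton and J. Serra, *Sharp isoperimetric inequalities via the ABP method*, J. Eur. Math. Soc. 18 (2016).

[CS] L. Caffarelli and L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).

[CGHL] Z. Cheng, C. Gui, Y. Hu and Q. Li, *The Pólya–Szegő conjecture for convex polygons with many sides*, arXiv:2609.18500.

[F] L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.

[FS] R. Frank and R. Seiringer, *Non-linear ground state representations and sharp Hardy inequalities*, J. Funct. Anal. 255 (2008).

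[G] R. Getoor, *First passage times for symmetric stable processes in space*, Trans. Amer. Math. Soc. 101 (1961).

[GP] K. Golden and G. Papanicolaou, *Bounds for effective parameters of heterogeneous media by analytic continuation*, Comm. Math. Phys. 90 (1983).

[GHL] C. Gui, Y. Hu and Q. Li, *A quantitative Pólya–Szegő theorem for tangential polygons*, arXiv:2607.28768.

[KMM] K. Kinateder, P. McDonald and D. Miller, *Exit time moments, boundary value problems, and the geometry of domains in Euclidean space*, Probab. Theory Related Fields 111 (1998).

[L] Y. Li, *A proof of the polygonal Faber–Krahn inequality*, arXiv:2611.27968.

[MM] P. McDonald and R. Meyers, *Dirichlet spectrum and heat content*, J. Funct. Anal. 200 (2003); arXiv:math/0205098.

[PW] L. Payne and H. Weinberger, *An optimal Poincaré inequality for convex domains*, Arch. Rational Mech. Anal. 5 (1960).

[PS] G. Pólya and G. Szegő, *Isoperimetric Inequalities in Mathematical Physics*, Princeton University Press, 1951.

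[SSV] R. Schilling, R. Song and Z. Vondraček, *Bernstein Functions: Theory and Applications*, 2nd ed., De Gruyter, 2012.

[SZ] A. Solynin and V. Zalgaller, *An isoperimetric inequality for logarithmic capacity of polygons*, Ann. of Math. 159 (2004).

[ST] P. Stinga and J. Torrea, *Extension problem and Harnack's inequality for some fractional operators*, Comm. Partial Differential Equations 35 (2010).

[T] H. Tanaka, *Stochastic differential equations with reflecting boundary condition in convex regions*, Hiroshima Math. J. 9 (1979).

[V] J. Van Schaftingen, *Anisotropic symmetrization*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).

[W] H. Wang, *The Pólya–Szegő inequalities for polygons*, arXiv:2611.22305.
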